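\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\CE}{\mathcal E}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Simplicity of sloshing eigenvalues]{Simplicity of sloshing eigenvalues and absence of trapped waves in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every eigenvalue of the sloshing problem in a simply connected planar container is simple. This was asserted by Kuttler in 1984 and has been a conjecture since his proof was found to be incorrect. The same method shows that no two-dimensional bottom topography between two flat ends can trap a water wave, or reflect it totally, at any frequency. For periodic bottoms, it shows that the Bloch bands are monotone and do not overlap. The proofs compare the conformal and arc length parametrisations of the free surface, and use the concavity of the map from the first to the second.
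\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The sloshing problem}

Let $W$ be a domain in the lower half-plane $\HH=\{x+iy:y<0\}$ whose boundary contains an interval $F$ of the real axis. The sloshing problem on $W$ is
\begin{equation}\label{eq:slosh}
\begin{cases}
\Delta u=0&\text{in }W;\\
\partial_yu=\sigma u&\text{on }F;\\
\partial_\nu u=0&\text{on }\partial W\setminus\overline F.
\end{cases}
\end{equation}
It describes the small oscillations of a heavy ideal fluid with free surface $F$. The eigenvalues $\sigma$ are proportional to the squares of the frequencies, and they form the spectrum of the Dirichlet-to-Neumann map on $F$. See \cite{FK,KMV} for the history of the problem, and \cite{GP} for its place in spectral geometry.

\begin{defi}
A \emph{container} is a simply connected domain $W\subset\HH$, together with a bounded interval $F=(a,b)\subset\R$, such that $W$ contains an open triangle with base $F$.
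\end{defi}

The triangle excludes cusps at the two ends of $F$. Every bounded simply connected Lipschitz domain in $\HH$ with $F$ in its boundary is a container. The definition also allows slits, rough walls and unbounded domains.

Let $\CE(W)$ be the space of $u\in H^1_{\mathrm{loc}}(W)$ with $\nabla u\in L^2(W)$. An eigenfunction of \eqref{eq:slosh} is a nonzero $u\in\CE(W)$ such that
\begin{equation}\label{eq:weak}
\int_W\nabla u\cdot\nabla\varphi=\sigma\int_Fu\varphi\de x
\end{equation}
for all $\varphi\in\CE(W)$. The trace from the triangle to $L^2(F)$ is compact, so the eigenvalues of a container, repeated with multiplicity, form a sequence
\[
0=\sigma_0<\sigma_1\le\sigma_2\le\dots\nearrow\infty.
\]

\subsection{Multiplicity of the eigenvalues}

Kuttler \cite{Kuttler} stated that all the $\sigma_k$ are simple. His argument relied on the claim that no nodal line has both ends on $F$. Kozlov, Kuznetsov and Motygin \cite{KKM} found counterexamples to that claim, and gave a different argument for the first eigenvalue $\sigma_1$. Simplicity of the whole spectrum has since been a conjecture, see \cite{KKM,LPPS}.

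At the other end of the spectrum, Levitin, Parnovski, Polterovich and Sher \cite{LPPS} proved that if sufficiently regular walls meet $F$ at acute angles $\alpha$ and $\beta$, then
\[
(b-a)\sigma_k=\pi\Big(k+\frac12\Big)-\frac{\pi^2}{8}\Big(\frac1\alpha+\frac1\beta\Big)+o(1).
\]
They also treated right angles under an additional hypothesis. For such containers, all but finitely many eigenvalues are therefore simple. Our main result proves the conjecture, with no restriction on the index or on the size of the angles.

\begin{thm}\label{thm:main}
All sloshing eigenvalues of a container are simple. Moreover, a real eigenfunction $u_k$ associated with $\sigma_k$ has limits along $F$ at $a$ and $b$, and
\begin{equation}\label{eq:sign}
(-1)^k\,u_k(a)\,u_k(b)>0.
\end{equation}
\end{thm}

Thus every mode moves the waterline on both walls.

\begin{cor}
If a container is symmetric about the perpendicular bisector of $F$, then $u_k$ is even for even $k$ and odd for odd $k$.
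\end{cor}

\begin{proof}
By simplicity $u_k$ is either even or odd, and \eqref{eq:sign} decides which.
\end{proof}

The Steklov--Dirichlet problem is obtained by imposing $u=0$ on the walls. In \eqref{eq:weak}, one then replaces $\CE(W)$ by the closure of $C_c^\infty(W\cup F)$. For $W=\HH$ this is the eigenvalue problem for the Cauchy process on an interval, whose spectrum was shown to be simple by Kulczycki, Kwa\'snicki, Ma{\l}ecki and St\'os \cite{KKMS}. Their result extends to every container.

\begin{thm}\label{thm:dir}
All Steklov--Dirichlet eigenvalues of a container are simple.
\end{thm}

Simple connectivity cannot be removed from Theorem \ref{thm:main}.

\begin{prop}\label{prop:example}
There is a rectangular tank with one submerged rectangular obstacle for which $\sigma_1=\sigma_2$.
\end{prop}

\subsection{Waves over an uneven bottom}

A \emph{layer} is a simply connected domain $W\subset\HH$ of bounded depth which contains a strip $\R\times(-\eps,0)$. Its free surface is $F=\R$. A solution of \eqref{eq:slosh} in a layer is required to have finite Dirichlet integral on bounded subsets of $W$, and to satisfy \eqref{eq:weak} for all $\varphi\in\CE(W)$ vanishing for large $|x|$. The layer has \emph{flat ends} if it coincides with a strip $\{-h_\pm<y<0\}$ when $\pm x$ is large.

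The uniqueness problem for such layers goes back to Kreisel \cite{Kreisel}. It asks whether there can be a \emph{trapped mode}, that is, a nonzero solution decaying in both ends. Trapped modes have been excluded under various conditions by Kreisel, by Vainberg and Maz'ya \cite{VM}, by Fitz-Gerald and Grimshaw \cite{FG} and by Simon and Ursell \cite{SU}; see also \cite[Chapter 2]{KMV}. To our knowledge, all previous results restrict either the shape of the bottom or the frequency. In the opposite direction, McIver found trapped modes in the presence of surface-piercing bodies \cite{McIver96} and of submerged bodies \cite{McIver00}. We show that the bottom alone never produces one.

\begin{thm}\label{thm:trapped}
Let $W$ be a layer with flat ends and let $\sigma>0$. If a solution of \eqref{eq:slosh} is bounded in one end and tends to zero in the other, then it vanishes identically. In particular, $W$ has no trapped modes.
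\end{thm}

Define $k_\pm>0$ by $k_\pm\tanh(k_\pm h_\pm)=\sigma$. A solution is \emph{outgoing} at $\pm\infty$ if it equals $c_\pm e^{\pm ik_\pm x}\cosh k_\pm(y+h_\pm)+o(1)$ there.

\begin{cor}
In a layer with flat ends, for every $\sigma>0$, the only solution which is outgoing in both ends is zero. The transmission coefficient of an incident wave is never zero.
\end{cor}

\begin{proof}
By Green's formula, the flux $\Im\int\bar u\,\partial_xu\de y$ is the same in both ends. For an outgoing solution it is a positive multiple of $|c_+|^2$ and a negative multiple of $|c_-|^2$. Hence $c_\pm=0$, and Theorem \ref{thm:trapped} applies. A totally reflected wave would be bounded in one end and would tend to zero in the other.
\end{proof}

Suppose now that $W$ is a Lipschitz layer invariant under $x\mapsto x+L$. Imposing $u(x+L,y)=e^{i\theta}u(x,y)$ gives the Bloch eigenvalues $\sigma_0(\theta)\le\sigma_1(\theta)\le\dots$, which are continuous and even in $\theta$. Craig, Gazeau, Lacave and Sulem \cite{CGLS} developed this Bloch theory and described the gaps opened by a small periodic perturbation of a flat bottom. The next result needs no smallness assumption.

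\begin{thm}\label{thm:periodic}
For a periodic Lipschitz layer, each $\sigma_k$ is strictly monotone on $[0,\pi]$, and $\max\sigma_k\le\min\sigma_{k+1}$. In particular, the Bloch eigenvalues are simple for $0<\theta<\pi$, and at most double for $\theta\in\{0,\pi\}$.
\end{thm}

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

Our first step resembles the reduction used by Lagac\'e and St-Amant \cite{LS} for Dirichlet-to-Neumann maps on surfaces, which originates with Rozenblum \cite{Roz} and Guillemin--Melrose (see \cite{Edward}). A conformal map transfers the problem to a model domain, where the geometry of the boundary is recorded by a density $\rho$. One then conjugates by the change of variable $x=\int\rho\de t$. For harmonic functions, the result is $|D_x|$ up to a smoothing operator. If $w$ is holomorphic with real part $u$, the eigenvalue equation thus becomes
\begin{equation}\label{eq:ode}
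\frac{\mathrm dw}{\mathrm dx}=-i\sigma w,
\end{equation}
with an error that is negligible as $\sigma\to\infty$. This bounds the multiplicities of large eigenvalues on smooth boundaries.

To reach all eigenvalues, we control the effect of the change of variable by its sign. The imaginary part of \eqref{eq:ode} holds with no error in the variable $x$, and Cauchy's theorem for $w^2$ holds in the variable $t$. We choose the half-plane as the model, with $F$ corresponding to $t>0$. If $u(b)=0$, then $w$ decays at infinity fast enough for these two facts to give
\[
\int_0^\infty(\Im w)^2\,(1/\rho)'\de t=0.
\]
Since the fluid lies below its free surface, the conformal map sends the half-plane into itself. This forces $\rho'<0$, whatever the shape of the walls. Hence $w=0$, and $u\mapsto u(b)$ is injective on each eigenspace.

The closest earlier argument that we know is due to Frank, Lenzmann and Silvestre \cite{FLS}. They use a monotonicity formula in the style of Cabr\'e and Sol\`a-Morales \cite{CS} to show that, for a fractional Schr\"odinger operator with a radially monotone potential, a radial eigenfunction cannot vanish at the origin. Conformal maps, the stream function and integral identities are also classical tools for water waves \cite{Kreisel,FG,KMV,KKM}. The new points are that every container has a monotone density in the half-line coordinate, and that solutions vanishing at one end have enough decay to exploit it.

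\subsection{Plan of the paper}

Section \ref{sec:conf} transfers the problem to the half-plane and establishes the properties of $\rho$. Section \ref{sec:identity} derives two vanishing results from the change of variable. Section \ref{sec:general} proves simplicity for a general decreasing density, and Section \ref{sec:slosh} applies this to containers. Layers are treated in Section \ref{sec:layers}.

\subsection{Notation}

We write $z=x+iy$ for a point of $W$, $\zeta$ for a point of the model half-plane and $t$ for a point of its boundary. Solutions are real unless stated otherwise. The square root is the principal one, extended from $\HH$ to $\overline\HH$ by continuity. The constant $C$ may change from line to line.

\section{The Dirichlet-to-Neumann map in conformal coordinates}\label{sec:conf}

In this section $W$ is a container or a layer. We first construct the density, and then show that it is monotone.

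\subsection{Reduction to the half-plane}

Let $W^*$ be the reflection of $W$ in the real axis, and put $D=W\cup F\cup W^*$.

\begin{lem}
There is a conformal bijection $f:\C\setminus(-\infty,0]\to D$ which commutes with complex conjugation, maps $\HH$ onto $W$, and maps $(0,\infty)$ increasingly onto $F$.
\end{lem}

\begin{proof}
The set $D$ is open, because $W$ contains a lower half-disk around each point of $F$. It is simply connected, being made of two simply connected pieces glued along an interval, and $D\ne\C$. Choose a Riemann map with $f(1)\in F$ and $f'(1)>0$. By uniqueness it commutes with conjugation. By injectivity, $f(\zeta)$ is then real exactly when $\zeta$ is real. The remaining claims follow from $D\cap\R=F$ and $f'(1)>0$.
\end{proof}

We define the \emph{density} of $W$ by
\[
\rho(t)=f'(t)>0,\qquad t>0.
\]
The Dirichlet integral is conformally invariant. Therefore $U=u\circ f$ transforms \eqref{eq:weak} into
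\begin{equation}\label{eq:weighted}
\int_\HH\nabla U\cdot\nabla\varphi=\sigma\int_0^\infty\rho\,U\varphi\de t.
\end{equation}
This says that $U$ is harmonic, with normal derivative $\sigma\rho U$ on the positive axis and zero on the negative axis. For the Steklov--Dirichlet problem, $U$ and $\varphi$ are instead required to vanish on the negative axis.

\subsection{Monotonicity of the density}

The next lemma is where we use in an essential way that all of $W$ lies below the line containing $F$.

\begin{lem}\label{lem:pick}
On $(0,\infty)$ we have $\rho'<0$ and $(t^2\rho)'\ge0$.
\end{lem}

\begin{proof}
The function $f$ maps the upper half-plane into itself, and is analytic and real on $(0,\infty)$. By the Nevanlinna representation of such functions \cite[Chapter II]{Donoghue},
\[
f(\zeta)=c_0+c_1\zeta+\int_{[0,\infty)}\Big(\frac{r}{1+r^2}-\frac1{r+\zeta}\Big)\de\mu(r),
\]
where $c_0\in\R$, $c_1\ge0$, and $\mu$ is a nonnegative measure for which $(1+r^2)^{-1}$ is integrable. If $\mu$ were zero, $F$ would be a half-line, which it is not. Both claims now follow from
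\[
\rho(t)=c_1+\int_{[0,\infty)}\frac{\de\mu(r)}{(r+t)^2}.\qedhere
\]
\end{proof}

\begin{defi}
A smooth function $\rho:(0,\infty)\to(0,\infty)$ is \emph{admissible} if $\rho'<0$ and, for some $\gamma>0$,
\begin{equation}\label{eq:adm}
t\rho(t)\le C\min(t^\gamma,t^{-\gamma}).
\end{equation}
\end{defi}

\begin{lem}\label{lem:adm}
The density of a container is admissible.
\end{lem}

\begin{proof}
For $x\in F$, put $d(x)=\operatorname{dist}(x,\partial D)$ and $m(x)=\min(x-a,b-x)$. Since $D$ contains the triangle and its reflection, $cm\le d\le m$ for some $c>0$. The conformal radius of $\C\setminus(-\infty,0]$ at $t>0$ is $4t$, so that of $D$ at $f(t)$ is $4t\rho(t)$. By the Schwarz lemma and Koebe's theorem, it lies between $d(f(t))$ and $4d(f(t))$. With $\gamma=c/4$, we obtain
\[
\gamma\,m(f(t))\le tf'(t)\le m(f(t)).
\]
Integrating the first inequality gives $b-f(t)\le Ct^{-\gamma}$ for large $t$, and $f(t)-a\le Ct^\gamma$ for small $t$. The second inequality then gives \eqref{eq:adm}. Monotonicity is Lemma \ref{lem:pick}.
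\end{proof}

\section{Transformation of the boundary condition}\label{sec:identity}

Throughout this section, $\sigma>0$ and $\rho$ is smooth and positive on $(0,\infty)$.

\subsection{The equation in arc length}

\begin{defi}
A \emph{complex potential} is a holomorphic function $w=U+iV$ on $\HH$, continuous on $\overline\HH\setminus\{0\}$ and smooth up to the positive axis, such that
\begin{equation}\label{eq:potential}
UV=0\quad\text{for }t<0,\qquad V'=-\sigma\rho U\quad\text{for }t>0.
\end{equation}
\end{defi}

Since $\mathrm dx=\rho\de t$, the second condition is the imaginary part of \eqref{eq:ode}.

\begin{lem}\label{lem:potential}
Let $U$ be of class $H^1$ on compact subsets of $\overline\HH\setminus\{0\}$, and satisfy \eqref{eq:weighted} for all $\varphi\in C_c^\infty(\overline\HH\setminus\{0\})$. Then $U$ is the real part of a unique complex potential with $V=0$ on the negative axis.
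\end{lem}

\begin{proof}
By boundary regularity for the Neumann and Robin conditions, $U$ is smooth on $\overline\HH\setminus\{0\}$. So is its harmonic conjugate $V$. By the Cauchy--Riemann equations, $V'$ is minus the outward normal derivative of $U$. Hence $V'=-\sigma\rho U$ on the positive axis. On the negative axis $V$ is equal to a constant, which we subtract.
\end{proof}

Let $w$ be a complex potential and let $R$ be a smooth real function on $[t_1,t_2]\subset(0,\infty)$. Since $(V^2)'=-2\sigma\rho UV$, integration by parts gives
\begin{equation}\label{eq:identity}
\sigma\int_{t_1}^{t_2}\Im(w^2)\,R\de t
=\int_{t_1}^{t_2}V^2\Big(\frac R\rho\Big)'\de t-\Big[V^2\,\frac R\rho\Big]_{t_1}^{t_2}.
\end{equation}
We also note that if $V$ vanishes on an interval of the positive axis, then so does $U$, and $w=0$ by the reflection principle.

\subsection{Vanishing at an end of the free surface}

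\begin{prop}\label{prop:end}
Suppose that $\rho'<0$, and that $\rho(t)=O(1/t)$ as $t\to\infty$. Let $w$ be a bounded complex potential such that, for some $\delta>0$,
\[
w(\zeta)=O(|\zeta|^{-1/2-\delta})\qquad\text{as }\zeta\to\infty.
\]
Then $w=0$.
\end{prop}

\begin{proof}
Apply Cauchy's theorem to $w^2$ on $\HH\cap\{\eps<|\zeta|<T\}$. The integrals over the two semicircles tend to zero as $\eps\to0$ and $T\to\infty$. Since $w^2$ is real on the negative axis, we get
\[
\int_0^\infty\Im(w^2)\de t=0.
\]
Take $R=1$ in \eqref{eq:identity} and drop the boundary term at $\eps$, which has a favourable sign:
\begin{equation}\label{eq:ineq}
\int_\eps^TV^2\,(1/\rho)'\de t\le\sigma\int_\eps^T\Im(w^2)\de t+\frac{V(T)^2}{\rho(T)}.
\end{equation}
Because $V(\infty)=0$ and $\rho$ is decreasing,
\[
\frac{|V(T)|}{\rho(T)^{1/2}}\le\frac{\sigma}{\rho(T)^{1/2}}\int_T^\infty\rho\,|U|\de t\le\sigma\int_T^\infty\rho^{1/2}|U|\de t=O(T^{-\delta}).
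\]
The right-hand side of \eqref{eq:ineq} therefore tends to zero. As $(1/\rho)'>0$, it follows that $V=0$ on the positive axis.
\end{proof}

\subsection{Vanishing at an interior point of the free surface}

The following variant will be used only for periodic layers.

\begin{prop}\label{prop:three}
Suppose that $\rho'\le0$ and $(t^2\rho)'\ge0$. Then the bounded complex potentials with $V=0$ on the negative axis form a real vector space of dimension at most three.
\end{prop}

\begin{proof}
We show that $U(1)=V(1)=U'(1)=0$ implies $w=0$. These conditions and \eqref{eq:potential} give $w(1)=w'(1)=0$, so that $w=O(|\zeta-1|^2)$. Put
\[
R(\zeta)=\frac{\zeta+1}{(\zeta-1)^3}.
\]
The function $w^2R$ is continuous at $1$, bounded near $0$, and $O(|\zeta|^{-2})$ at infinity. It is real on the negative axis. Cauchy's theorem gives $\int_0^\infty\Im(w^2)R\de t=0$.

On $(0,1)$ and on $(1,\infty)$ respectively, we write
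\[
\frac R\rho=-\frac{1+t}{(1-t)^3}\cdot\frac1\rho
\qquad\text{and}\qquad
\frac R\rho=\frac{1+t^{-1}}{(1-t^{-1})^3}\cdot\frac1{t^2\rho}.
\]
Hence $(R/\rho)'<0$ on both intervals. Apply \eqref{eq:identity} on each of them. The boundary terms at $1$ vanish, so
\[
\sigma\int_\eps^T\Im(w^2)R\de t=\int_\eps^TV^2\Big(\frac R\rho\Big)'\de t+\frac{V(\eps)^2R(\eps)}{\rho(\eps)}-\frac{V(T)^2R(T)}{\rho(T)}
\]
for $\eps<1<T$. All three terms on the right are nonpositive, and the left-hand side tends to zero. Thus $V=0$ on the positive axis.
\end{proof}

\section{Eigenvalues for a general admissible density}\label{sec:general}

Let $\rho$ be admissible. We consider \eqref{eq:weighted} on $\CE(\HH)$, which we call the Neumann case, and on the subspace of functions vanishing on the negative axis, which we call the Dirichlet case. We show that a single linear condition on an eigenfunction yields the decay needed in Proposition \ref{prop:end}.

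\subsection{Behaviour at infinity}

\begin{lem}\label{lem:holder}
In either case, an eigenfunction $U$ with $\sigma>0$ is the real part of a complex potential which is continuous on $\overline\HH\cup\{\infty\}$ and satisfies $V(\infty)=0$. In the Neumann case, $V=0$ on the negative axis.
\end{lem}

\begin{proof}
Consider first the Neumann case. A Cayley transform identifies $\CE(\HH)$ with $H^1$ of the unit disk. It turns $\rho$ into a density $\tilde\rho$ on the circle, equal to $(1+t^2)\rho(t)/2$ on one half and to zero on the other. By \eqref{eq:adm}, $\tilde\rho\in L^p$ for some $p>1$. The trace of $U$ lies in $L^q$ for all $q<\infty$. Hence the normal derivative $g=\sigma\tilde\rho U$ lies in $L^r$ for any fixed $r\in(1,p)$.

In the disk variable $\xi$, the real part of $\xi\,\mathrm dw/\mathrm d\xi$ is the Poisson integral of $g$. By the theorem of M.~Riesz, $\mathrm dw/\mathrm d\xi$ belongs to the Hardy space of exponent $r$. Consequently $w$ is continuous on the closed disk, and its boundary values have a derivative in $L^r$, see \cite[Chapters 3 and 4]{Duren}. In particular,
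\begin{equation}\label{eq:holder}
\|U\|_{C^{1-1/r}(\mathbb S^1)}\le C\big(1+\sigma\|\tilde\rho\|_{L^p}\big)\|U\|_{H^1}.
\end{equation}
Normalising $V$ as in Lemma \ref{lem:potential} gives $V(\infty)=0$ by continuity.

In the Dirichlet case, consider $U(\eta^2)$ in the quadrant $\{\Re\eta>0,\ \Im\eta<0\}$, and extend it as an odd function of $\Re\eta$. The extension belongs to $\CE(\HH)$. It satisfies the weak Robin condition on the whole real axis, with density $2|s|\rho(s^2)$. This density obeys a bound of the form \eqref{eq:adm} in $|s|$, so the same argument gives the continuity of $w$. We choose the additive constant so that $V(\infty)=0$. Conditions \eqref{eq:potential} hold because $U=0$ on the negative axis.
\end{proof}

\begin{lem}\label{lem:cauchy}
Let $h$ be holomorphic in $\HH$, continuous on $\overline\HH\setminus\{0\}$ and real on the negative axis, with $|h(\zeta)|\le C(|\zeta|^{1/2}+|\zeta|^{-1/2})$. Suppose that $g=\Im h|_{(0,\infty)}$ is of class $C^1$ and that, for some $\beta\in(0,1)$,
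\[
|g(t)|+t|g'(t)|\le Ct^{-\beta},\qquad t>0.
\]
Then there is $c\in\R$ such that $|h(\zeta)-c|\le C|\zeta|^{-\beta}$ on $\overline\HH\setminus\{0\}$.
\end{lem}

\begin{proof}
For $\zeta\in\HH$, put $r=|\zeta|$ and
\[
G(\zeta)=-\frac1\pi\int_0^\infty\frac{g(t)}{t-\zeta}\de t.
\]
We have $|t-\zeta|\ge r/2$ for $t<r/2$, and $|t-\zeta|\ge t/2$ for $t>2r$. These two ranges contribute $O(r^{-\beta})$. In the remaining range,
\[
|g(t)-g(r)|\le Cr^{-\beta-1}|t-r|\le Cr^{-\beta-1}|t-\zeta|,
\]
while $\int_{r/2}^{2r}(t-\zeta)^{-1}\de t$ is bounded independently of $\zeta$. Thus $|G(\zeta)|\le Cr^{-\beta}$.

The function $\Im G$ is the Poisson integral of $g$, extended by zero to the negative axis. Hence $\Im(h-G)$ tends to zero on $\R\setminus\{0\}$, and $h-G$ extends by reflection to $\C\setminus\{0\}$. The extension is $o(|\zeta|^{-1})$ at zero and $o(|\zeta|)$ at infinity. It is therefore a real constant.
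\end{proof}

\subsection{Simplicity}

\begin{thm}\label{thm:weighted}
For an admissible density, all eigenvalues of \eqref{eq:weighted} are simple, in both the Neumann and the Dirichlet case. In the Neumann case, every eigenfunction satisfies $U(0)\ne0$ and $U(\infty)\ne0$.
\end{thm}

\begin{proof}
The eigenvalue zero occurs only in the Neumann case, with constant eigenfunctions. Let $\sigma>0$, let $U$ lie in the corresponding eigenspace, and let $w$ be given by Lemma \ref{lem:holder}. Then $w$ is bounded and depends linearly on $U$. Moreover $V(t)=\sigma\int_t^\infty\rho U$. By \eqref{eq:adm}, for $\beta\ge0$ and $0\le\beta'\le\beta+\gamma$, we have on $(0,\infty)$ the implication
\begin{equation}\label{eq:gain}
|U|\le Ct^{-\beta}\quad\Longrightarrow\quad|V|+t|V'|\le Ct^{-\beta'}.
\end{equation}

\textbf{Step 1: the Neumann case.} Suppose that $U(\infty)=0$. Assume that $|w|\le C|\zeta|^{-\beta}$ for some $\beta\ge0$, and put $\beta'=\min(\beta+\gamma,3/4)$. By \eqref{eq:gain}, Lemma \ref{lem:cauchy} applies to $h=w$ with exponent $\beta'$. The constant is $c=w(\infty)=0$, so $|w|\le C|\zeta|^{-\beta'}$. Starting from $\beta=0$, we reach the exponent $3/4$ in finitely many steps. Proposition \ref{prop:end} gives $w=0$.

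The linear functional $U\mapsto U(\infty)$ is thus injective on the eigenspace, which must be one-dimensional.

\textbf{Step 2: the value at zero.} Still in the Neumann case, suppose that $U(0)=0$. The function $\overline{w(1/\bar\zeta)}$ is a complex potential for the density $t^{-2}\rho(1/t)$, and vanishes at infinity. This density satisfies \eqref{eq:adm}, which is all that the iteration in Step 1 used. Hence $|w|\le C|\zeta|^{3/4}$.

It follows that $V'=-\sigma\rho U$ is $O(t^{-1/4})$ at zero and $O(t^{-1})$ at infinity. Extended by zero to the negative axis, $V$ is locally absolutely continuous with $V'\in L^2(\R)$. The proof of Lemma \ref{lem:cauchy} shows that $w$ is a constant plus the Cauchy integral of $V$. Differentiating and integrating by parts, we see that $w'$ is the Cauchy integral of $V'$. Thus, up to sign, $U'$ is the Hilbert transform of $V'$ on $\R$. That transform is antisymmetric on $L^2(\R)$, so
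\[
0=\int_\R U'V'\de t=-\frac\sigma2\int_0^\infty\rho\,(U^2)'\de t=\frac\sigma2\int_0^\infty\rho'\,U^2\de t.
\]
There are no boundary terms because $\rho U^2$ tends to zero at both ends. Since $\rho'<0$, we get $U=0$ on the positive axis, and hence $w=0$.

\textbf{Step 3: the Dirichlet case.} Now $w$ is purely imaginary on the negative axis, so $\zeta^{\pm1/2}w$ are real there. Assume that $|w|\le C|\zeta|^{-\beta}$, and let $0\le\beta'\le\beta+\gamma$ with $\beta'<1/2$. By \eqref{eq:gain}, Lemma \ref{lem:cauchy} applies to $h=\zeta^{-1/2}w$ with exponent $\beta'+1/2$. Since $h$ vanishes at infinity, $|w|\le C|\zeta|^{-\beta'}$. By iteration this holds for all $\beta'\in[0,1/2)$.

One more use of \eqref{eq:gain} gives $|V|+t|V'|\le Ct^{-1/2-\delta}$ for some $\delta\in(0,1/2)$. Lemma \ref{lem:cauchy}, applied to $h=\zeta^{1/2}w$, yields
\[
w(\zeta)=c\,\zeta^{-1/2}+O(|\zeta|^{-1/2-\delta}),
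\]
where $c\in\R$ depends linearly on $U$. If $c=0$, then $w=0$ by Proposition \ref{prop:end}. The eigenspace is again one-dimensional.
\end{proof}

\section{Sloshing eigenvalues}\label{sec:slosh}

We now return to containers and prove the statements made about them in the introduction.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:dir}]
Simplicity follows from Lemma \ref{lem:adm} and Theorem \ref{thm:weighted}. By Lemma \ref{lem:holder}, the limits $u_k(a)=U_k(0)$ and $u_k(b)=U_k(\infty)$ exist.

To prove \eqref{eq:sign}, let $\rho_0$ be the density of $W$ and $\rho_1$ that of the rectangle $(0,\pi)\times(-1,0)$. The densities $\rho_s=(1-s)\rho_0+s\rho_1$, $0\le s\le1$, are admissible. On the circle they form a continuous path in some $L^p$ with $p>1$. The forms $\int\rho_sU^2$ on $H^1$ of the disk therefore depend continuously on $s$ in norm. By the min--max principle, the $k$-th eigenvalue is continuous in $s$.

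Let $U_{k,s}$ be a $k$-th eigenfunction with $\int\rho_sU_{k,s}^2=1$. It is unique up to sign by Theorem \ref{thm:weighted}. These functions are bounded in $H^1$, and by \eqref{eq:holder} their traces are bounded in a H\"older norm. If $s_n\to s$, every subsequence of $U_{k,s_n}$ thus has a further subsequence converging weakly in $H^1$ and uniformly on the circle. The limit is a normalised eigenfunction for the $k$-th eigenvalue of $\rho_s$, so it equals $\pm U_{k,s}$.

Hence $U_{k,s}(0)U_{k,s}(\infty)$ is continuous in $s$, and it never vanishes by Theorem \ref{thm:weighted}. For the rectangle, the eigenfunction is a multiple of $\cos(kx)\cosh k(y+1)$, and the product has the sign of $(-1)^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $Q=(-1,1)\times(-1,0)$ and $F=(-1,1)$. Consider the connected family of closed rectangles $K\subset Q$ which have sides parallel to the axes and are symmetric about $x=0$. Let $\sigma_{\mathrm e}(K)$ and $\sigma_{\mathrm o}(K)$ be the least positive eigenvalues of $Q\setminus K$ among even and odd functions. They are continuous in $K$, since nearby domains are related by almost isometric bi-Lipschitz maps fixing $F$. It suffices to show that $\sigma_{\mathrm e}-\sigma_{\mathrm o}$ changes sign.

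First let $K$ be a square shrinking to an interior point. Functions extend into $K$, with the same parity, at the cost of a bounded factor in the Dirichlet integral. Weak compactness and the variational principle show that the two eigenvalues tend to those of $Q$. These are $\pi\tanh\pi$ and $\frac\pi2\tanh\frac\pi2$, so $\sigma_{\mathrm e}>\sigma_{\mathrm o}$ for small squares.

Next let $K=[-\frac12,\frac12]\times[-\frac12,-\eps]$. The fluid consists of the channel $S=(-\frac12,\frac12)\times(-\eps,0)$ and a fixed connected Lipschitz domain $O$, glued along the ends of $S$. Take the function equal to $\cos\pi x$ on $S$ and to zero on $O$, and subtract its mean over $F$. This gives
\[
\sigma_{\mathrm e}\le\frac{\pi^2\eps/2}{1/2-2/\pi^2}<2\pi^2\eps.
\]
Now let $u$ be odd, with Dirichlet integral one. It has mean zero on $O$, so its trace is bounded in $L^4(\partial O)$ uniformly in $\eps$. Let $m(x)$ be its vertical average in $S$. With norms taken in $L^2(-\frac12,\frac12)$,
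\[
\|m'\|\le\eps^{-1/2},\quad m(0)=0,\quad|m(\pm\tfrac12)|\le C\eps^{-1/4},\quad\|u(\cdot,0)-m\|\le\eps^{1/2}.
\]
The Dirichlet Poincar\'e inequality for $m-2xm(\frac12)$ on the two half-intervals gives
\[
\|u\|_{L^2(F)}\le(2\pi)^{-1}\eps^{-1/2}+C\eps^{-1/4}.
\]
Thus $\sigma_{\mathrm o}\ge(4\pi^2-o(1))\eps$, which exceeds $\sigma_{\mathrm e}$ for small $\eps$.
\end{proof}

\section{Unbounded free surfaces}\label{sec:layers}

For a layer with flat ends, the decay required by Proposition \ref{prop:end} comes from separation of variables. At every frequency, the slowest evanescent mode decays strictly faster than $|\zeta|^{-1/2}$.

\begin{proof}[Proof of Theorem \ref{thm:trapped}]
Taking real and imaginary parts and reflecting if necessary, we may assume that $u$ is real, bounded on the left and tends to zero on the right. Write $h=h_+$.

\textbf{Step 1: the conformal map in the ends.} The map $\xi=e^{-\pi z/h}$ sends the right end onto an upper half-disk centred at zero. Compose $f^{-1}$ with a M\"obius map from $\HH$ to the unit disk, and regard the result as a function of $\xi$. Its modulus tends to one along the diameter, because $f^{-1}$ is proper. It therefore extends holomorphically across the diameter, with nonzero derivative there.

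Since $f^{-1}(x)\to\infty$ as $x\to+\infty$, we conclude that $1/\zeta$ is a holomorphic function of $\xi$ with a simple zero at $\xi=0$. Thus the right end corresponds to a neighbourhood of $\infty$ in $\HH$, where
\begin{equation}\label{eq:ends}
\Re f(\zeta)=\frac h\pi\log|\zeta|+O(1),\qquad\rho(t)=\frac h{\pi t}+O(t^{-2}).
\end{equation}
In the same way, the left end corresponds to a neighbourhood of $0$. It follows that $U=u\circ f$ satisfies the hypotheses of Lemma \ref{lem:potential}. Let $w$ be its complex potential. In each end, $v=V\circ f^{-1}$ vanishes on the bottom and satisfies $\partial_yv=\partial_xu$.

\textbf{Step 2: the rate of decay.} The transverse problem
\[
-Y''=\lambda Y,\qquad Y'(0)=\sigma Y(0),\qquad Y'(-h)=0
\]
has one negative eigenvalue, $-k_+^2$. Its other eigenvalues are $\kappa_1^2<\kappa_2^2<\dots$, where the $\kappa_n$ are the positive roots of $\kappa\tan(\kappa h)=-\sigma$. In particular,
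\[
\kappa_1h>\pi/2.
\]
Expand $u$ in the right end in the transverse eigenfunctions. As $u$ tends to zero, the oscillating and growing terms are absent. Hence $u$, $\partial_xu$ and $v$ are $O(e^{-\kappa_1x})$. By \eqref{eq:ends},
\[
w(\zeta)=O(|\zeta|^{-\kappa_1h/\pi})\qquad\text{as }\zeta\to\infty.
\]
In the left end, the analogous expansion has no growing terms, so $u$, $\partial_xu$ and $v$ are bounded there. Thus $w$ is bounded on $\HH$. By Lemma \ref{lem:pick} and \eqref{eq:ends}, Proposition \ref{prop:end} applies and gives $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:periodic}]
Under $f$, translation by $L$ becomes a nontrivial automorphism of $\HH$ preserving the positive axis. It is therefore a dilation $\zeta\mapsto q\zeta$, with $q>1$.

Let $u$ be a complex Bloch eigenfunction with $0<\theta<\pi$. Its eigenvalue is positive, and $U(q\zeta)=e^{i\theta}U(\zeta)$. Apply Lemma \ref{lem:potential} to $\Re U$ and $\Im U$, and call the conjugates $V_1$ and $V_2$. By the uniqueness in that lemma, $V_1+iV_2$ has the same multiplier $e^{i\theta}$. All these functions are continuous on the compact set $\overline\HH\cap\{1\le|\zeta|\le q\}$. Hence $\Re U$ and $\Im U$ have bounded complex potentials.

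Suppose that $\sigma_k(\theta)=\sigma_{j}(\vartheta)$ for distinct pairs $(k,\theta)$ and $(j,\vartheta)$, with $\theta,\vartheta\in(0,\pi)$. Choose linearly independent eigenfunctions $u_1,u_2$ for these pairs. Their multipliers have positive imaginary part, and those of $\bar u_1,\bar u_2$ have negative imaginary part. The four functions are therefore linearly independent. Their real and imaginary parts give four independent bounded complex potentials, contradicting Lemma \ref{lem:pick} and Proposition \ref{prop:three}.

Each $\sigma_k$ is thus injective on $(0,\pi)$, and by continuity it is strictly monotone on $[0,\pi]$. The open intervals $\sigma_k((0,\pi))$ are pairwise disjoint. Since $\sigma_k\le\sigma_{k+1}$ pointwise, we obtain $\max\sigma_k\le\min\sigma_{k+1}$. Finally, an equality $\sigma_k(\theta)=\sigma_{k+2}(\theta)$ would force $\sigma_{k+1}$ to be constant, which is impossible.
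\end{proof}

\end{document}
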